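\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{introthm}{Theorem}
\newtheorem{introcor}[introthm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\SL}{SL}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}

\title{A quadratic lower bound at most scales\\ for billiards in an arbitrary polygon}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A generalized diagonal of a polygon is a billiard trajectory from a vertex to a vertex. In a rational polygon, the number of generalized diagonals of length at most $L$ has order $L^2$. We prove the lower bound with no assumption on the angles, for most $L$: in every polygon the number is at least $cL^2$ outside a set of lengths of logarithmic density at most $\varepsilon$. After normalizing by the area and the angle sum, $c$ depends on $\varepsilon$ alone. The same holds for saddle connections on every closed flat surface with cone points. The proof rests on an estimate, proved in the appendix, which limits how quickly the cone points can gather into clusters when the surface is stretched in a random direction.
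\end{abstract}

\section{Introduction}

How many billiard trajectories of length at most $L$ join two vertices of a polygon $Q$? These trajectories are called \emph{generalized diagonals}. We write $N_Q(L)$ for their number, ignoring orientation and including the sides. If all angles of $Q$ are rational multiples of $\pi$, then Masur \cite{Masur88,Masur90} showed that $N_Q(L)$ is bounded above and below by multiples of $L^2$. For other polygons, the order of growth is a long-standing open problem, see \cite{Katok,Gutkin}. The goal of this paper is to obtain the quadratic lower bound for all polygons at most scales.

Katok \cite{Katok} proved that $N_Q$ always grows subexponentially. From below, the best published bound that we know for an arbitrary polygon is Troubetzkoy's quadratic bound for the complexity of the billiard \cite{Troubetzkoy}, which corresponds to \emph{linear} growth of $N_Q$. More is known for special classes. Hooper \cite{Hooper} constructed irrational polygons with superlinearly many families of periodic orbits, and Scheglov \cite{Scheglov} gave a superlinear bound for almost every right triangle. For topologically typical polygons, Krueger, Nogueira and Troubetzkoy \cite{KNT} obtained quadratic growth up to fluctuations.

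We work with a closed oriented flat surface $M$ that has a finite non-empty set $\Sigma$ of cone points. The cone angles are arbitrary positive numbers, and we denote their sum by $\Theta$. A \emph{saddle connection} is a geodesic segment, possibly self-intersecting, that meets $\Sigma$ exactly in its endpoints. Let $N(L)$ be the number of unoriented saddle connections of length at most $L$. The \emph{upper logarithmic density} of a set $E\subseteq[1,\infty)$ is
\[
\limsup_{R\to\infty}\frac{1}{\log R}\int_{E\cap[1,R]}\frac{dL}{L}.
\]

\begin{introthm}[Number of saddle connections]\label{thm:main}
For every $\varepsilon\in(0,\frac12]$ there is $c(\varepsilon)>0$ such that on every flat surface $M$,
\[
N(L)\ \geq\ c(\varepsilon)\cdot\frac{\Theta^2}{\area(M)}\cdot L^2
\]
for all $L\geq 1$ outside a set of upper logarithmic density at most $\varepsilon$. One can take $c(\varepsilon)=\varepsilon^{C/\varepsilon}$ with an absolute constant $C$.
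\end{introthm}

The exponent of $L$ and the factor $\Theta^2/\area(M)$ are both optimal. Indeed, a flat torus with any number of marked points has $N(L)\leq(1+o(1))\,\Theta^2L^2/(8\pi\area(M))$. Doubling a polygon along its boundary gives the statement for billiards.

\begin{introthm}[Number of generalized diagonals]\label{thm:polygon}
Let $Q$ be any polygon, let $\alpha$ be the sum of its interior angles, and let $\varepsilon\in(0,\frac12]$. Then
\[
N_Q(L)\ \geq\ c(\varepsilon)\cdot\frac{\alpha^2}{\area(Q)}\cdot L^2
\]
for all $L\geq1$ outside a set of upper logarithmic density at most $\varepsilon$.
\end{introthm}

In particular, if $\omega(L)\to\infty$ arbitrarily slowly, then $N_Q(L)\geq L^2/\omega(L)$ outside a set of logarithmic density zero.

The \emph{complexity} $p(n)$ of $Q$ is the number of sequences of $n$ sides that a billiard trajectory can hit consecutively. For it we obtain the order that is known in the rational case \cite{CHT}.

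\begin{introcor}[Cubic complexity]\label{cor:complexity}
For every convex polygon and every $\varepsilon>0$ there is $c>0$ such that $p(n)\geq cn^3$ for all $n$ outside a set of integers of upper logarithmic density at most $\varepsilon$.
\end{introcor}

\begin{rem}[The exceptional set]
We do not prove that the bound holds for \emph{every} large $L$, and we do not know whether it does. On the other hand, Theorem~\ref{thm:main} does not follow from a lower bound for an average of $N(L)/L^2$. Without a quadratic upper bound, such an average could be carried entirely by a sparse set of lengths at which $N(L)/L^2$ is very large.
\end{rem}

We now describe the proof. Place a long thin rectangle at random on $M$. If its area is large, then the cone points have to share rectangles for lack of room, and two cone points in one rectangle produce a saddle connection. This area argument is classical. Its weakness is that the saddle connections may be much shorter than the rectangle, so that the same few are found again and again. This happens when the cone points form tight clusters, as seen in the affine frame that makes the rectangle a square. On a translation surface, clustering is controlled by the quadratic upper bound or by recurrence in moduli space, see \cite{EM,Vorobets}. Neither is available here.

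We do not rule out clusters. We show that they can only form slowly, whereas a shortage of saddle connections forces them to dissolve quickly. To each scale with such a shortage we attach a list of depths, which record how tight the clusters were at various levels of clustering. When two consecutive depths are comparable, the scale is rare because the clusters need a long time to form again. Otherwise, the scale is preceded by intervals of many different sizes in which saddle connections are abundant, and it is rare for a measure-theoretic reason.

The slow formation of clusters comes from an inequality for Dirichlet energies. We prove it by expanding in Fourier modes in the angle and comparing two Cauchy--Riemann operators. This technique is due to Guillemin and Kazhdan \cite{GK}. For flat surfaces, such operators were developed by Forni \cite{Forni} and by Forni and Moll \cite{FM}; compare also the recent work on ergodicity of irrational triangles \cite{OpenAI}.

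\section{Clear rectangles on a flat surface}

The statement of Theorem~\ref{thm:main} is invariant under scaling, so from now on we assume
\[
2\pi\cdot\area(M)=\Theta .
\]
We fix $\rho\in(0,1]$ such that every saddle connection is longer than $2\rho$.

Let $S$ be the unit tangent bundle of $M\setminus\Sigma$. Its Liouville measure $\vol=dx\,d\theta$ has total mass $\Theta$. A point $\xi\in S$ determines an oriented orthonormal frame and so identifies its tangent plane with $\R^2$. For $v\in\R^2$, we obtain $\tau_v\xi$ by following the geodesic with initial velocity $v$ for unit time and transporting the frame in parallel. It is undefined if the geodesic meets $\Sigma$. The map $\tau_v$ is defined almost everywhere and preserves $\vol$, and $u\mapsto\tau_{(u,0)}$ is the geodesic flow.

A convex set $K\subseteq\R^2$ containing $0$ is \emph{clear at $\xi$} if $\tau_v\xi$ is defined for all $v\in K$. If $K$ is open, this means that $K$ is immersed in $M\setminus\Sigma$ by a local isometry that sends the standard frame at $0$ to $\xi$. In this case $K-w$ is clear at $\tau_w\xi$ for every $w\in K$.

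The unit directions leaving the cone points form a union of circles of total length $\Theta$. We denote such a direction by $\psi$. Only countably many of them are directions of saddle connections.

\begin{definition}[The functions $P$ and $q$]
For $a,b>0$ and $t,s\in\R$, set
\[
P(a,b)=\frac{1}{\Theta ab}\,\vol\Big\{\xi:\ \big(-\tfrac a2,\tfrac a2\big)\times\big(-\tfrac b2,\tfrac b2\big)\text{ is not clear at }\xi\Big\},
\qquad
q(t,s)=P\big(e^{t-s},e^{-t-s}\big).
\]
We call $t$ the \emph{time} and $s$ the \emph{depth}.
\end{definition}

One should think of $P$ as the number of clusters divided by the number of cone points, at the resolution of an $a\times b$ rectangle.

\begin{lem}[Properties of $P$]\label{lem:P}\leavevmode
\begin{enumerate}
\item[(i)] The function $P$ is continuous and non-increasing in each variable, and $P(a,b)\leq\min\{1,\frac1{ab}\}$.
\item[(ii)] For all $a,b,L>0$, we have
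\[
P(a,b)\leq P(L,b)+\frac{2b}{\Theta a}\,N(L+b).
\]
\item[(iii)] If $a,b\leq\rho$, then $P(a,b)=1$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix $b$, and let $\mathcal C$ be the set of $\xi$ at which the segment $\{0\}\times(-\frac b2,\frac b2)$ is not clear. Up to a null set, $\mathcal C$ is parametrized by the height $y\in(-\frac b2,\frac b2)$ at which the segment meets $\Sigma$, together with the direction $\psi$ in which it leaves that cone point towards $\xi$. If $u$ is the time of the geodesic flow, then $\vol=du\,dy\,d\psi$ along $\mathcal C$. Hence $\mathcal C$ is a cross-section with flux measure $\nu=dy\,d\psi$, of total mass $\Theta b$. Let $R$ be its return time, which is positive and finite almost everywhere.

For almost every $\xi$, the $a\times b$ rectangle is not clear exactly when the orbit of $\xi$ meets $\mathcal C$ at some time in $(-\frac a2,\frac a2)$. The set of these $\xi$ has measure $\int\min\{R,a\}\,d\nu$, so
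\begin{equation}\label{eq:kac}
P(a,b)=\frac1{\Theta b}\int_{\mathcal C}\min\Big\{\frac Ra,1\Big\}\,d\nu .
\end{equation}
Thus $P\leq1$, and $P$ is non-increasing in $a$. Rotating $\xi$ by a right angle shows that $P(a,b)=P(b,a)$. Since $ab\,P(a,b)$ is non-decreasing in each variable, $P$ is continuous. The bound $P\leq\frac1{ab}$ holds because $\vol(S)=\Theta$. This proves (i).

Between a point of $\mathcal C$ and its first return lies an immersed rectangle $(0,R)\times(-\frac b2,\frac b2)$ without cone points. It has cone points at boundary points $(0,y)$ and $(R,y')$. The chord joining these is an oriented saddle connection $e$ of length less than $R+b$. If $b\leq\rho$, this forces $R>\rho$, and (iii) follows from \eqref{eq:kac}.

Now fix $e$, and let $\beta\in(-\frac\pi2,\frac\pi2)$ be its angle with the flow direction. The point of $\mathcal C$ is determined by $(y,\beta)$, and $\nu=dy\,d\beta$ in these coordinates. Moreover, $R=|e|\cos\beta$ and $y'=y+|e|\sin\beta$, so $R\,d\nu=dy\,dy'$. Each oriented saddle connection therefore contributes at most $b^2$ to $\int R\,d\nu$, and
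\[
\int_{\{R<L\}}R\,d\nu\leq 2b^2N(L+b).
\]
Part (ii) follows from \eqref{eq:kac} and the inequality $\min\{\frac Ra,1\}\leq\min\{\frac RL,1\}+\frac Ra\mathbf 1_{R<L}$.
\end{proof}

In particular, $q(t,s)$ is non-decreasing in $s$, and $q(t,s)\leq e^{2s}$. The remaining input is the following estimate, whose proof is postponed to the appendix.

\begin{prop}[Clusters form slowly]\label{prop:slow}
For all $t,T\geq0$, $s\in\R$ and $H\geq1$, we have
\[
q(t,s)\leq 20\Big(1+\frac TH\Big)\Big(q(t+T,\,s+2H)+e^{-H}\Big).
\]
\end{prop}

\section{Two types of deficient scales}

Fix an integer $J\geq2$, and define
\[
\delta=J^{-2},\qquad \eta_j=\Big(\frac{\delta}{200}\Big)^j\quad(1\leq j\leq J),\qquad \Lambda=\log\frac1{\eta_J},\qquad h=64\Lambda .
\]
We call $\ell\in\R$ a \emph{deficient scale} if
\[
N(2e^\ell)<\Theta\, e^{2\ell-2h}.
\]
Our aim is to show that these scales have upper density $O(1/J)$. Set $\ell_0=\Lambda+\log\frac1\rho$.

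\begin{lem}[Depths of a deficient scale]\label{lem:depths}
Let $\ell\geq\ell_0$ be deficient and $1\leq j\leq J$. There are real numbers $\sigma_j$, $s_j$ and $t_j$ with the following properties.
\begin{enumerate}
\item[(i)] We have $-\frac\Lambda2\leq\sigma_j\leq\frac{s_j}2$ and $16\Lambda\leq s_j\leq2\ell$. Also, $t_j\geq0$ and $\ell-2s_j\leq t_j\leq\ell-\frac h2$.
\item[(ii)] We have $q(\ell+\sigma_j,\sigma_j)=\eta_j$ and $q(t_j,s_j)<2\eta_j$.
\item[(iii)] There is an interval $I_j\subseteq[\ell-2s_j,\ell-\frac{s_j}2]\cap[\log\rho,\infty)$ of length $\frac{s_j}4$ that contains no deficient scale.
\end{enumerate}
\end{lem}

\begin{proof}
By Lemma~\ref{lem:P}(i), $P(e^\ell,b)\to0$ as $b\to\infty$. By parts (ii) and (iii) of that lemma with $a=\rho$, we have $P(e^\ell,b)\to1$ as $b\to0$. So we can choose $b$ with $P(e^\ell,b)=\eta_j$. Define $\sigma=\sigma_j$ by $b=e^{-\ell-2\sigma}$. Then $q(\ell+\sigma,\sigma)=\eta_j$. From $\eta_j\leq e^{2\sigma}$ we get $\sigma\geq-\frac\Lambda2$, and hence $b\leq e^{\Lambda-\ell}\leq\rho$.

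We keep the width $b$ fixed and shorten the rectangle. That is, we consider the continuous non-decreasing function
\[
G(s)=P\big(e^{\ell+2\sigma-2s},b\big)=q(\ell+2\sigma-s,\,s).
\]
Since $\ell$ is deficient, Lemma~\ref{lem:P}(ii) with $L=e^\ell$ gives $G(s)\leq\eta_j+2e^{2(s-2\sigma-h)}$. Put $s^0=2\sigma+\frac h2$, so that $s^0\geq31\Lambda$. Then
\begin{equation}\label{eq:flat}
G(s)\leq\eta_j+2e^{-h}<\tfrac32\eta_j\qquad\text{for all }s\leq s^0 .
\end{equation}
On the other hand, $G(s)=1$ as soon as $\ell+2\sigma-2s\leq\log\rho$. Let $s_j$ be the smallest $s\geq s^0$ with $G(s)\geq(2-\frac1s)\eta_j$, and let $t_j=\ell+2\sigma-s_j$. Then
\[
s_j>s^0,\qquad G(s_j)=\Big(2-\frac1{s_j}\Big)\eta_j,\qquad t_j-s_j\geq\log\rho .
\]
This proves (ii).

The inequality $s_j>s^0$ gives $\sigma\leq\frac{s_j}2$, $s_j\geq16\Lambda$ and $t_j\leq\ell-\frac h2$. Next, $t_j\geq\ell-\Lambda-s_j\geq\ell-2s_j$. Adding $t_j+s_j\geq\ell-\Lambda$ to $t_j-s_j\geq\log\rho$ gives $t_j\geq0$. Finally, $s_j\leq t_j+\log\frac1\rho\leq2\ell$. This proves (i).

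For (iii), we claim that $G(\frac78s_j)\leq(2-\frac8{7s_j})\eta_j$. This follows from the minimality of $s_j$ if $\frac78s_j\geq s^0$, and from \eqref{eq:flat} otherwise. Hence
\[
G(s_j)-G\big(\tfrac78s_j\big)\geq\frac{\eta_j}{7s_j}.
\]
Apply Lemma~\ref{lem:P}(ii) with $a=e^{t_j-s_j}$ and $L=e^{t_j-3s_j/4}$. For these values, $P(a,b)=G(s_j)$, $P(L,b)=G(\frac78s_j)$, $b/a=e^{-2t_j}$ and $b\leq\rho\leq L$. We obtain
\[
N(2L)\geq\Theta\,e^{2t_j}\,\frac{\eta_j}{14s_j}.
\]
Let $I_j=[t_j-\frac34s_j,\,t_j-\frac12s_j]$. For $u\in I_j$ we have
\[
N(2e^u)\geq N(2L)\geq\Theta\,e^{2u}\,\eta_j\,\frac{e^{s_j}}{14s_j}\geq\Theta\,e^{2u-2h},
\]
so $u$ is not deficient. The position of $I_j$ follows from $\ell-\Lambda-s_j\leq t_j\leq\ell$, from $s_j\geq16\Lambda$ and from $t_j-s_j\geq\log\rho$.
\end{proof}

For every deficient $\ell\geq\ell_0$ we fix one choice of these numbers.

\begin{definition}[Crowded and spread scales]
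A deficient scale $\ell\geq\ell_0$ is \emph{crowded} if $s_j\leq\frac32s_{j+1}$ for some $j<J$. It is \emph{spread} if $s_{j+1}<\frac23s_j$ for all $j<J$.
\end{definition}

Every deficient scale $\ell\geq\ell_0$ is of one of these types. Below, $|\cdot|$ denotes outer Lebesgue measure, and the terms $O(1)$ may depend on $M$ and $J$ but not on $X$.

\section{The crowded case}

We place a slowly increasing function between two level curves of $q$. For $j<J$ and $t\geq0$, define
\[
m_j(t)=\inf\big\{s'+\delta(t-t'):\ 0\leq t'\leq t,\ \ q(t',s')\geq\eta_j\big\}.
\]
This is finite because $q(0,s')=1$ for large $s'$. It is at least $-\frac\Lambda2$ because $q(t',s')\leq e^{2s'}$. By construction, $m_j(t)-\delta t$ is non-increasing.

\begin{lem}[Separation of two levels]\label{lem:separation}
Let $t\geq0$. If $q(t,s)\geq\eta_j$, then $m_j(t)\leq s$. If $q(t,s)<2\eta_{j+1}$, then $m_j(t)\geq s-2\Lambda$.
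\end{lem}

\begin{proof}
The first statement is immediate. For the second, let $0\leq t'\leq t$ and $q(t',s')\geq\eta_j$. We use Proposition~\ref{prop:slow} at $(t',s')$, with $T=t-t'$ and $H=\Lambda+\frac12\delta T$. Since $1+\frac TH\leq\frac3\delta$, this gives
\[
q\big(t,\,s'+\delta T+2\Lambda\big)\geq\frac{\delta\eta_j}{60}-e^{-\Lambda}\geq\frac{10}3\eta_{j+1}-\eta_{j+1}>2\eta_{j+1}.
\]
As $q$ is non-decreasing in the depth, $s<s'+\delta T+2\Lambda$. Now take the infimum over $(t',s')$.
\end{proof}

\begin{thm}[Measure of the crowded scales]\label{thm:crowded}
The crowded scales in $[\ell_0,X]$ have outer measure at most $\frac{320}J\,X+O(1)$.
\end{thm}

\begin{proof}
Fix $j<J$, and let $E_j$ be the set of deficient $\ell\in[\ell_0,X]$ with $s_j\leq\frac32s_{j+1}$. For $\ell\in E_j$, write
\[
s=s_{j+1},\qquad t^-=t_{j+1},\qquad t^+=\ell+\sigma_j .
\]
By Lemma~\ref{lem:depths}(i), we have $t^-\leq\ell-\frac h2<t^+$ and $\sigma_j\leq\frac34s$. The interval $[t^-,t^+]$ lies in $[\ell-2s,\ell+2s]$ and in $[0,2X]$. Lemma~\ref{lem:depths}(ii) and Lemma~\ref{lem:separation} give
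\[
m_j(t^-)-m_j(t^+)\geq(s-2\Lambda)-\tfrac34s\geq\tfrac18s .
\]
Hence the non-increasing function $m_j(t)-\delta t$ drops by at least $\frac s8$ on $[t^-,t^+]$. Its total drop on $[0,2X]$ is at most $m_j(0)+\frac\Lambda2+2\delta X$.

By the Vitali covering lemma, there is a disjoint subfamily of the intervals $[\ell-2s,\ell+2s]$ whose fivefold dilates cover $E_j$. Summing over this subfamily,
\[
|E_j|\leq\sum20s=160\sum\frac s8\leq320\,\delta X+O(1).
\]
There are fewer than $J$ values of $j$, and $\delta=J^{-2}$.
\end{proof}

\section{The spread case}

Here we use only the intervals $I_j$. The tool is the Marcinkiewicz integral, see \cite[Chapter I]{Stein}.

\begin{thm}[Measure of the spread scales]\label{thm:spread}
The spread scales in $[\ell_0,X]$ have outer measure at most $\frac{2048}J\,X+O(1)$.
\end{thm}

\begin{proof}
Let $E$ be the set of all deficient scales in $[\ell_0,X]$, which we may assume to be non-empty. For $\ell\in E$, set
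\[
\mathcal I(\ell)=\int_{\log\rho}^{\ell}\frac{\dist(u,E)}{(\ell-u)^2}\,du .
\]
If $\dist(u,E)>0$, then $\int_{E\cap(u,\infty)}(\ell-u)^{-2}\,d\ell\leq\dist(u,E)^{-1}$. So Fubini's theorem gives
\begin{equation}\label{eq:marc}
\int_E\mathcal I(\ell)\,d\ell\leq X+\log\frac1\rho .
\end{equation}

Let $\ell$ be spread. The middle half of $I_j$ has length $\frac{s_j}8$. On it, $\dist(u,E)\geq\frac{s_j}{16}$ and $\ell-u\leq2s_j$. The integral over $I_j$ is therefore at least $\frac1{512}$. Since $I_j\subseteq[\ell-2s_j,\ell-\frac{s_j}2]$ and $(\frac23)^4<\frac14$, the intervals $I_j$ and $I_k$ are disjoint when $|j-k|\geq4$. Hence $\mathcal I(\ell)\geq\frac J{2048}$. The statement follows from \eqref{eq:marc} and Markov's inequality.
\end{proof}

\section{Proof of the main theorem}

We can now combine the two cases.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorems~\ref{thm:crowded} and~\ref{thm:spread}, the deficient scales in $[0,X]$ have measure at most $\frac{2400}JX+O(1)$. Choose $J=\lceil2400/\varepsilon\rceil$. Then the lengths $L=2e^\ell$ with $\ell$ deficient have upper logarithmic density at most $\varepsilon$. For all other lengths,
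\[
N(L)\geq\frac{e^{-2h}}4\,\Theta L^2=\frac{e^{-2h}}{8\pi}\cdot\frac{\Theta^2}{\area(M)}\cdot L^2 .
\]
The last form of the inequality is invariant under scaling, and so is logarithmic density. Finally, $\frac{1}{8\pi}e^{-2h}=\frac1{8\pi}(200J^2)^{-128J}\geq\varepsilon^{C/\varepsilon}$ for an absolute constant $C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:polygon}]
Glue two copies of $Q$ along their boundaries, and let $\Sigma$ be the set of vertices. The resulting flat surface has $\Theta=2\alpha$ and area $2\area(Q)$. Its saddle connections project to generalized diagonals of the same length, and this projection is at most two-to-one. Hence $N_Q(L)\geq\frac12N(L)$, and Theorem~\ref{thm:main} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:complexity}]
For $k\geq1$, let $N_c(k)$ be the number of oriented generalized diagonals, other than sides, that have at most $k$ links. Let $N_c(0)$ be the number of vertices. For a convex polygon, \cite[Theorem~1.1]{CHT} states that $p(n)=\sum_{k=0}^{n-1}N_c(k)$.

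A trajectory that stays near a vertex of angle $\vartheta$ is reflected at most $\pi/\vartheta+1$ times. So a trajectory of length $L$ has at most $C_Q(L+1)$ links. Hence there is $\kappa>0$ such that $p(n)\geq\frac n4N_Q(\kappa n)$ for large $n$.

This is at least $cn^3$ unless the whole interval $[\kappa(n-1),\kappa n]$ lies in the exceptional set of Theorem~\ref{thm:polygon}. These intervals have disjoint interiors, and the $n$-th has logarithmic length at least $\frac1n$. So the exceptional integers have upper logarithmic density at most $\varepsilon$.
\end{proof}

\section{Appendix}

In this appendix we prove Proposition~\ref{prop:slow}. The idea is to take a cutoff function around the cone points at time $t+T$ and to average it over directions. Averaging does not increase the energy. The average is therefore a cutoff function of small energy at time $t$, and such a function can exist only if there are few clusters at time $t$.

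\subsection{Clear ellipses}

Let $\D$ be the open unit disk, let $g_t=\operatorname{diag}(e^t,e^{-t})$, and let $k_\varphi$ be the rotation by $\varphi$. For $v\in\R^2$, let $\partial_v$ be the vector field on $S$ that generates the flow $u\mapsto\tau_{uv}$. It depends linearly on $v$. These vector fields commute and are divergence-free, as one sees in a flat chart. For $B\in\SL(2,\R)$ and a Lipschitz function $f$ on $S$, define
\[
|\nabla_Bf|^2=|\partial_{Be_1}f|^2+|\partial_{Be_2}f|^2,\qquad
\mathcal E_B(f)=\int_S|\nabla_Bf|^2\,d\vol .
\]
Also define
\[
d_B(\xi)=\sup\{r:\ rB\D\text{ is clear at }\xi\}.
\]
This function is positive and bounded, and it tends to $0$ at the cone points. If $rB\D$ is clear at $\xi$ and $|w|<r$, then $(r-|w|)B\D$ is clear at $\tau_{Bw}\xi$. Similarly, a small rotation of $\xi$ or a small change of $B$ changes $d_B$ by a factor correspondingly close to $1$. So $d_B(\xi)$ is locally Lipschitz in $(B,\xi)$, and $|\nabla_Bd_B|\leq1$ almost everywhere.

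If $B$ has operator norm $e^t$, then $B\D$ is a rotated copy of $g_t\D$. The ellipse $rg_t\D$ lies between the centered rectangles with sides $re^{\pm t}$ and $2re^{\pm t}$. Since $\vol$ is invariant under rotation and $P$ is non-increasing, we get
\begin{equation}\label{eq:compare}
\Theta r^2\,q(t,-\log r)\ \leq\ \vol\{d_B<r\}\ \leq\ 4\Theta r^2\,q(t,-\log r).
\end{equation}

\begin{lem}[Poincar\'e inequality near the cone points]\label{lem:poincare}
Let $0<r_0<r$, and let $f$ be a real Lipschitz function that vanishes on $\{d_B\leq r_0\}$. Then
\[
\int_{\{d_B<r\}}f^2\,d\vol\leq\frac{r^2}2\,\log\frac r{r_0}\cdot\mathcal E_B(f).
\]
\end{lem}

\begin{proof}
Call $v$ a \emph{contact} of $\xi$ if $v$ lies on the boundary of $d_B(\xi)B\D$ and $\tau_v\xi$ is undefined. Then the geodesic with initial velocity $v$ reaches $\Sigma$ exactly at time $1$. Every $\xi$ has a contact, because $d_B(\xi)$ is maximal.

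Given a direction $\psi$ at a cone point and $v\in\R^2\setminus\{0\}$, go out for the distance $|v|$ in direction $\psi$. At the endpoint, take the frame in which the way back has coordinates $v$. Denote the result, when defined, by $\Psi(\psi,v)\in S$. Polar coordinates show that $\Psi$ locally carries $d\psi\,dv$ to $\vol$.

Let $\mathcal V$ be the set of $(\psi,v)$ for which $v$ is a contact of $\Psi(\psi,v)$. Then $\Psi(\mathcal V)=S$. Let $(\psi,v)\in\mathcal V$ and $0<\lambda<1$. Shrinking the ellipse towards $v$ by the factor $\lambda$ gives a clear ellipse whose closure meets the original boundary only in $v$. So $\lambda v$ is the unique contact of $\Psi(\psi,\lambda v)$. It follows that $\mathcal V$ is star-shaped in $v$, and that $\Psi$ is injective on $\mathcal V$ after removing at most one point from each ray. Hence $\Psi\colon\mathcal V\to S$ is an isomorphism of measure spaces.

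Write $v=xBw$ with $|w|=1$ and $x>0$. Then $d_B=x$ on $\mathcal V$, and the measure is $x\,dx\,dw\,d\psi$. Consider a ray $0<x<x_{\max}$ of $\mathcal V$. For $x<\min\{r,x_{\max}\}$, the Cauchy--Schwarz inequality gives
\[
f(x)^2\leq\log\frac r{r_0}\int_0^{x_{\max}}f'(y)^2\,y\,dy .
\]
Multiply by $x$, integrate over $x$, and then integrate over all rays. Since $|f'|\leq|\nabla_Bf|$ almost everywhere, this is the statement.
\end{proof}

\subsection{Averaging over directions}

\begin{lem}[Energy of an average]\label{lem:average}
Let $B\in\SL(2,\R)$, $T\geq0$ and $B_\varphi=Bk_\varphi g_T$. Let $(\varphi,\xi)\mapsto f_\varphi(\xi)$ be a real Lipschitz function with compact support on $(\R/2\pi\mathbb Z)\times S$, and let $\bar f=\frac1{2\pi}\int f_\varphi\,d\varphi$. Then
\[
\mathcal E_B(\bar f)\leq\frac1{2\pi}\int_0^{2\pi}\mathcal E_{B_\varphi}(f_\varphi)\,d\varphi .
\]
\end{lem}

\begin{proof}
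Put $Y_i=\partial_{Be_i}$ and $D_\pm=Y_1\pm iY_2$. Let $w$ be a complex Lipschitz function with compact support in $S$. The fields $Y_1$ and $Y_2$ commute and are divergence-free, so
\[
\int Y_1w\cdot Y_2\bar w\,d\vol=\int Y_2w\cdot Y_1\bar w\,d\vol .
\]
For smooth $w$ this is integration by parts, and the general case follows by approximation. Consequently, with norms taken in $L^2(S)$,
\begin{equation}\label{eq:isometry}
\|D_+w\|^2=\|D_-w\|^2=\mathcal E_B(w).
\end{equation}

A direct computation gives
\[
\partial_{B_\varphi e_1}+i\,\partial_{B_\varphi e_2}=e^{-i\varphi}\big(\cosh T\cdot D_++e^{2i\varphi}\sinh T\cdot D_-\big).
\]
Let $w_n$ be the $n$-th Fourier coefficient of $f_\varphi$ in $\varphi$, and let $a_n=\|D_+w_n\|$. By Parseval's identity, the triangle inequality and \eqref{eq:isometry},
\begin{align*}
\frac1{2\pi}\int_0^{2\pi}\mathcal E_{B_\varphi}(f_\varphi)\,d\varphi
&=\sum_{n\in\mathbb Z}\big\|\cosh T\cdot D_+w_n+\sinh T\cdot D_-w_{n-2}\big\|^2\\
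&\geq\sum_{n=0,-2,-4,\dots}\big(a_n\cosh T-a_{n-2}\sinh T\big)^2 .
\end{align*}
For real $x$ and $y$ we have
\[
(x\cosh T-y\sinh T)^2=x^2-y^2+(x\sinh T-y\cosh T)^2\geq x^2-y^2 .
\]
The sequence $(a_n)$ is square-summable, so the last sum is at least the telescoping sum $\sum(a_n^2-a_{n-2}^2)=a_0^2$. As $w_0=\bar f$, this equals $\mathcal E_B(\bar f)$.
\end{proof}

\subsection{Proof of the clustering estimate}

\begin{proof}[Proof of Proposition~\ref{prop:slow}]
Let $B=g_t$, $B_\varphi=g_tk_\varphi g_T$, $r=e^{-s}$ and $r_1=re^{-H}$. Write $e^{t_\varphi}$ for the operator norm of $B_\varphi$. The upper left entry of $B_\varphi$ is $e^{t+T}\cos\varphi$, so
\begin{equation}\label{eq:norm}
e^{t+T}|\cos\varphi|\leq e^{t_\varphi}\leq e^{t+T}.
\end{equation}
Set $q_\varphi=q(t_\varphi,s+H)$, and let $\bar q$ be its mean over $\varphi$. By \eqref{eq:compare} and the monotonicity of $q$ in the depth,
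\begin{equation}\label{eq:future}
\vol\{d_{B_\varphi}<x\}\leq4\Theta x^2q_\varphi\qquad\text{for all }x\geq r_1 .
\end{equation}

Let $\chi(x)$ be $0$ for $x\leq r_1$, be $\frac1H\log\frac x{r_1}$ for $r_1\leq x\leq r$, and be $1$ for $x\geq r$. Define $f_\varphi=\chi\circ d_{B_\varphi}$. This family vanishes near the cone points and satisfies the hypotheses of Lemma~\ref{lem:average}. Integration by parts and \eqref{eq:future} give
\[
\mathcal E_{B_\varphi}(f_\varphi)\leq\frac1{H^2}\int_{\{r_1<d_{B_\varphi}<r\}}\frac{d\vol}{d_{B_\varphi}^2}
\leq\frac{1+2H}{H^2}\cdot4\Theta q_\varphi\leq\frac{12\,\Theta}H\,q_\varphi .
\]
So the average $\bar f$ satisfies $\mathcal E_B(\bar f)\leq12\Theta\bar q/H$. Since $0\leq\bar f\leq1$, inequality \eqref{eq:future} also gives
\[
\int_S(1-\bar f)^2\,d\vol\leq\int_S(1-\bar f)\,d\vol\leq4\Theta r^2\bar q .
\]

We have $B_\varphi\D\supseteq e^{-T}B\D$ and hence $d_{B_\varphi}\leq e^Td_B$. Therefore $\bar f$ vanishes on $\{d_B\leq re^{-H-T}\}$. Now \eqref{eq:compare}, the inequality $1\leq2\bar f^2+2(1-\bar f)^2$ and Lemma~\ref{lem:poincare} yield
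\[
\Theta r^2q(t,s)\leq\vol\{d_B<r\}\leq r^2(H+T)\cdot\frac{12\,\Theta\bar q}H+8\Theta r^2\bar q
\leq20\Big(1+\frac TH\Big)\Theta r^2\bar q .
\]

It remains to bound $\bar q$. If $|\cos\varphi|\geq e^{-H}$, then by \eqref{eq:norm} both sides of the rectangle that defines $q_\varphi$ are at least as long as the corresponding sides for $q(t+T,s+2H)$. So $q_\varphi\leq q(t+T,s+2H)$ for these $\varphi$. The other angles make up a proportion $\frac2\pi\arcsin(e^{-H})\leq e^{-H}$ of the circle, and for them $q_\varphi\leq1$. Hence $\bar q\leq q(t+T,s+2H)+e^{-H}$, which completes the proof.
\end{proof}

\end{document}
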